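\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{C}P^2}
\newcommand{\RP}{\mathbb{R}P^2}

\title{Equivalent exotic surfaces in small 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every rational surface contains two connected surfaces that are topologically isotopic and related by an ambient diffeomorphism, but are not smoothly isotopic. The examples include tori in $\CP$, projective planes in $S^2\times S^2$, and infinitely many 2-spheres in $\CP\#2(-\CP)$, one of which is a complex curve. If disconnected surfaces are allowed, $S^4$ is the only connected sum of copies of $\pm\CP$ and $S^2\times S^2$ that contains no such pair.
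\end{abstract}

\maketitle

\section{Introduction}

Two surfaces in a 4-manifold may be isotopic in the topological category without being isotopic in the smooth one. Most known pairs of this kind are told apart by showing that no diffeomorphism of the 4-manifold takes one surface to the other. There is a more delicate possibility: the surfaces may agree up to diffeomorphism and still fail to be isotopic. No invariant of the pair (4-manifold, surface) can detect this. We use the following terminology, which comes from \cite{KMalT}.

\begin{defn}\label{def}
Two closed smooth surfaces $\Sigma_1,\Sigma_2$ in an oriented smooth 4-manifold $X$ form an \emph{equivalent exotic pair} if
\begin{itemize}
\item[(i)] some topological ambient isotopy takes $\Sigma_1$ to $\Sigma_2$,
\item[(ii)] no smooth isotopy does, and
\item[(iii)] some orientation-preserving diffeomorphism of $X$ takes $\Sigma_1$ to $\Sigma_2$.
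\end{itemize}
\end{defn}

\begin{rem}\label{S4}
There is no such pair in $S^4$. Indeed, a surface in $S^4$ lies in a ball, and by the disk theorem an orientation-preserving diffeomorphism is isotopic to one that fixes this ball. In particular, the exotic projective planes in $S^4$ of Miyazawa \cite{Miy} and the recently announced exotic 2-knot \cite{OAI} do not satisfy (iii). Exotic diffeomorphisms of $S^4$ \cite{KPT} do not produce examples in other 4-manifolds either, since a diffeomorphism supported in a ball preserves the isotopy class of every surface.
\end{rem}

Baraglia \cite{Bar} found the first equivalent exotic surfaces, in connected sums of copies of $K3$ and $S^2\times S^2$. Auckly \cite{Auc} found them in sufficiently stabilized simply-connected 4-manifolds. Konno, Mallick and Taniguchi \cite{KMalT} asked when such pairs exist, and looked for them in 4-manifolds with simpler intersection forms. They obtained projective planes in a closed 4-manifold with $b_2=13$ and spheres in one with $b_2=14$, as well as smaller examples with non-empty boundary. To our knowledge these are the smallest closed simply-connected examples in the literature.

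Our main theorem answers the existence question for the standard 4-manifolds. It shows that Remark~\ref{S4} describes the only exception.

\begin{thm}\label{main}
Let $X$ be a connected sum of copies of $\CP$, $-\CP$ and $S^2\times S^2$. Then $X$ contains an equivalent exotic pair of surfaces if and only if $X\neq S^4$. If $X$ is $S^2\times S^2$ or $\CP\#n(-\CP)$ with $n\geq0$, the surfaces can be chosen connected.
\end{thm}

Theorem~\ref{main} is derived from the next two results.

\begin{thm}\label{planes}
Each of $S^2\times S^2$ and $\CP\#(-\CP)$ contains an equivalent exotic pair of projective planes with simply-connected complements. For $n\geq2$, the manifold $\CP\#n(-\CP)$ contains infinitely many projective planes with simply-connected complements, any two of which form an equivalent exotic pair.
\end{thm}

\begin{ex}
The pair in $S^2\times S^2=\mathbb{C}P^1\times\mathbb{C}P^1$ is easy to describe. Take the two rational curves
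\[
\{w=z^3\}\qquad\text{and}\qquad\{z=w^3\},
\]
and form the connected sum of each with the standard $\RP\subset S^4$ of normal Euler number $2$. The resulting surfaces are exchanged by $(z,w)\mapsto(w,z)$. They are topologically isotopic and not smoothly isotopic.
\end{ex}

\begin{thm}\label{tori}
There is a torus $\Sigma\subset\CP$, topologically isotopic to a cubic curve, such that $\Sigma$ and its complex conjugate form an equivalent exotic pair.
\end{thm}

For 2-spheres we reach $b_2=3$.

\begin{thm}\label{spheres}
Let $m\geq1$, and let $k\geq10$ be an integer that is not a square. Then $m\CP\#2(-\CP)$ contains infinitely many spheres of self-intersection $-k$ with simply-connected complements, any two of which form an equivalent exotic pair. For $m=1$, one of them is the negative section in a one-point blow-up of the $k$-th Hirzebruch surface.
\end{thm}

\begin{rem}
Each sphere in Theorem~\ref{spheres} meets some sphere of square zero transversely in one point. So in Gabai's light bulb theorem \cite{Gab}, it is not enough that each of the two spheres has a dual of its own, even in $\CP\#2(-\CP)$.
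\end{rem}

\begin{rem}
The definition in \cite{KMalT} concerns embeddings. The examples in Theorems~\ref{planes} and~\ref{spheres} satisfy that definition too: they are embeddings $f^j\circ i$, for a diffeomorphism $f$, that are topologically isotopic as maps. Theorem~\ref{tori} is only a statement about submanifolds, because complex conjugation changes the sign of the homology class of $\Sigma$.
\end{rem}

The proofs adapt a construction that Konno, Mukherjee and Taniguchi \cite{KMukT} introduced for hypersurfaces. They start with a non-smoothable homeomorphism of a piece $W$ with $b^+(W)=1$. Wall's theorem gives a diffeomorphism $f$ of a closed manifold containing $W$ that imitates this homeomorphism on homology. The theorem of Perron and Quinn then shows that $f(\partial W)$ is an exotic copy of $\partial W$.

We take $W$ to be the exterior of a surface, and the difficulty is size. A rational surface has non-smoothable homeomorphisms only when $b^-\geq10$ \cite{Wall,FM}. The new point is that a large normal Euler number can take the place of the missing negative classes. The exterior of such a surface in a very small manifold embeds in a second closed manifold with $b^+=1$ and $b^-\geq10$, and we find the obstruction there. The tori in $\CP$ follow the same outline, but their obstruction comes from rim surgery \cite{FSrim,Kim}, which was first applied to plane curves in \cite{Fin}.

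We do not settle the following.

\begin{ques}
Does $\CP$, $S^2\times S^2$ or $\CP\#(-\CP)$ contain an equivalent exotic pair of spheres? Can the surfaces in Theorem~\ref{main} always be chosen connected?
\end{ques}

\section{Proof of main results}

\subsection{Non-smoothable homeomorphisms}

Homology has integer coefficients unless stated otherwise, and we identify $H^2$ with $H_2$ on a closed 4-manifold. When $b^+=1$, the non-zero real classes of non-negative square form two connected components, which we call \emph{half-cones}. The first lemma is a form of the argument that Kronheimer and Mrowka used for the Thom conjecture \cite{KM}.

\begin{lem}\label{sign}
Let $Z$ be a closed simply-connected smooth 4-manifold with $b^+(Z)=1$, and let $c$ be a characteristic class with $c^2>\sigma(Z)$. If $A_1,A_2\subset Z$ are smoothly embedded oriented spheres whose classes lie in the same half-cone, then $(c\cdot A_1)(c\cdot A_2)\geq0$.
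\end{lem}

\begin{proof}
Suppose that $c\cdot A_1>0>c\cdot A_2$. Blow up $A_i\cdot A_i$ points on $A_i$, away from the other sphere, and pass to the proper transforms. Add to $c$ the exceptional classes over $A_1$ and subtract those over $A_2$. The new class is characteristic and $c^2-\sigma$ is unchanged. The two inequalities still hold, and the spheres still lie in a common half-cone. So we may assume that $A_i\cdot A_i=0$. Let $T_i$ be the torus obtained by adding a trivial handle to $A_i$.

Since $c^2-\sigma(Z)$ is a positive multiple of $8$, the Seiberg--Witten moduli space of $c$ has non-negative expected dimension. For a metric $g$, let $\omega_g$ be the class of a self-dual harmonic form, chosen in the half-cone of the $A_i$. If $c\cdot\omega_g\neq0$, the invariant defined by $g$ and a small perturbation depends only on the sign of $c\cdot\omega_g$. The two values differ by $\pm1$ \cite{KM,LL}.

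Now insert a long flat neck along the boundary of a tubular neighborhood of $T_i$. As its length goes to infinity, the ray of $\omega_g$ converges to the ray of $[T_i]$. Since $c\cdot T_i\neq0$, the unperturbed equations have no solution once the neck is long enough \cite{KM,MST}. Taking $i=1$ and $i=2$ shows that both values vanish, a contradiction.
\end{proof}

In the complement of a projective plane, the normal Euler number enters the inequality. The proof uses the inverse of the rational blowdown of a $(-4)$-sphere \cite{FSrat}, an operation also used for Lagrangian projective planes in \cite{BLW}. Related inequalities for definite 4-manifolds appear in \cite{LRS}.

\begin{prop}\label{twisted}
Let $X$ be a closed simply-connected smooth 4-manifold with $b^+(X)=1$. Let $P\subset X$ be a projective plane with normal Euler number $e\geq0$. Suppose that $t\in H_2(X)$ satisfies
\begin{equation}\label{cond}
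t\cdot x\equiv x\cdot x+[P]\cdot x \pmod 2\quad\text{for all }x\in H_2(X),
\qquad t^2+e-2>\sigma(X).
\end{equation}
If $A_1,A_2\subset X\setminus P$ are smoothly embedded oriented spheres whose classes lie in the same half-cone, then $(t\cdot A_1)(t\cdot A_2)\geq0$.
\end{prop}

\begin{proof}
Blow up $e+1$ points near $P$, away from the $A_i$, and tube $P$ to the exceptional spheres. This gives a projective plane $P'$ of normal Euler number $-1$ in $X'=X\#(e+1)(-\CP)$. The congruence in \eqref{cond} holds for $(X',P')$ with the same class $t$, since the two terms on its right side change by the same amount.

Let $W'$ be the exterior of $P'$. A push-off of an exceptional sphere meets $P'$ once, so $W'$ is simply-connected. We have $H_3(X',W')=H^1(\RP)=0$ and $H_2(X',W')=H^2(\RP)=\Z/2$. Hence
\begin{equation}\label{even}
H_2(W')=\{x\in H_2(X') : [P']\cdot x\equiv0 \bmod 2\}.
\end{equation}
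Applying the congruence to an integral lift of $[P']$ shows that $t\in H_2(W')$. It also shows that $t\cdot x\equiv x\cdot x$ for all $x\in H_2(W')$.

The standard $\RP\subset\CP$ has normal Euler number $-1$, and its complement is a neighborhood of a conic. So the neighborhood of $P'$ has the same oriented boundary as the disk bundle $D$ over $S^2$ with Euler number $-4$. Put $Z=W'\cup D$, and let $C$ be the zero section of $D$. Then $Z$ is simply-connected and
\[
b^+(Z)=1,\qquad\sigma(Z)=\sigma(X)-e-2 .
\]
By the Mayer--Vietoris sequence, the quotient of $H_2(Z)$ by $H_2(W')\oplus\Z C$ is $\Z/4$.

Consider the two homomorphisms $H_2(Z)\to\Z/2$ given by
\[
y\mapsto t\cdot y+y\cdot y\qquad\text{and}\qquad y\mapsto C\cdot y .
\]
Both vanish on $H_2(W')\oplus\Z C$. The second is non-zero, because the meridian of $C$ bounds in $W'$. There is only one non-zero homomorphism $\Z/4\to\Z/2$, so the first is zero or equals the second. Thus one of $t$ and $t+C$ is characteristic on $Z$; call it $c$. Then $c^2\geq t^2-4>\sigma(Z)$ and $c\cdot A_i=t\cdot A_i$. Lemma~\ref{sign} gives the result.
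\end{proof}

To construct homeomorphisms we use a theorem of Boyer \cite{Boy}. Let $W$ be a compact simply-connected 4-manifold bounded by a rational homology sphere. Then every isometry of $H_2(W)$ that acts trivially on $H_2(W)^*/H_2(W)\cong H_1(\partial W)$ is induced by a homeomorphism that is the identity on $\partial W$. This applies to the reflection $r_u$ in any class $u\in H_2(W)$ of square $-1$ or $-2$, because $r_u(x)-x\in\Z u$ for all $x\in H_2(W)^*$.

The following theorem is the main ingredient of the paper.

\begin{thm}\label{nonsmooth}
In each of the following cases there are a smooth surface $\Sigma\subset X$ and an isometry $\varphi$ of $H_2(X)$ such that $\varphi$ is induced by a homeomorphism $h$ of $(X,\Sigma)$, but by no diffeomorphism of $(X,\Sigma)$.
\begin{enumerate}
\item $X=S^2\times S^2$ or $\CP\#(-\CP)$, and $\Sigma$ is a projective plane.
\item $X=\CP\#n(-\CP)$ with $n\geq2$, and $\Sigma$ is a projective plane.
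\item $X=2\CP\#m(-\CP)$ with $m\geq1$, and $\Sigma$ is a sphere whose self-intersection is any given non-square $k\geq10$.
\item $X=\CP$, $\Sigma$ is a torus, and $\varphi=-1$.
\end{enumerate}
In \textup{(1)--(3)}, the complement of $\Sigma$ is simply-connected and $h$ is the identity near $\Sigma$. In \textup{(2)} and \textup{(3)}, no power $\varphi^j$ with $j\neq0$ is induced by a diffeomorphism of $(X,\Sigma)$.
\end{thm}

\begin{proof}[Proof of \textup{(1)} and \textup{(2)}]
Suppose that $X$ contains a sphere $S$, and a sphere $\Phi$ of square zero that meets $S$ transversely in one point. Let $\Sigma$ be the connected sum of $S$ with the standard $\RP\subset S^4$ of normal Euler number $2$, formed away from $\Phi$. Then $\Sigma$ has normal Euler number $e=S\cdot S+2$, and $[\Sigma]=[S]$ modulo $2$.

The exterior $W$ of $\Sigma$ is simply-connected, since $\Phi$ meets $\Sigma$ once. As in \eqref{even}, $H_2(W)$ is the index two subgroup of classes that have even intersection with $S$. In particular $\partial W$ is a rational homology sphere. By Boyer's theorem, any product of reflections in classes of $H_2(W)$ of square $-1$ or $-2$ is induced by a homeomorphism $h$ of $X$ that is the identity near $\Sigma$.

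Take two parallel copies of $\Phi$. Remove their intersections with $\Sigma$ by tubing them together along an arc in $\Sigma$. The normal bundle of $\Sigma$ is non-orientable, so we can choose the arc to make the orientations of the two copies match. This gives a sphere
\[
A\subset X\setminus\Sigma,\qquad[A]=2[\Phi].
\]
If a diffeomorphism $g$ of $(X,\Sigma)$ induces $\varphi^j$, then $g(A)$ is a sphere in $X\setminus\Sigma$ in the class $\varphi^j[A]$. Reflections in negative classes preserve each half-cone. By Proposition~\ref{twisted}, to rule out $g$ it is enough to find $t$ satisfying \eqref{cond} with
\begin{equation}\label{sep}
t\cdot[A]>0>t\cdot\varphi^j[A].
\end{equation}

Let $X=S^2\times S^2$, with $a=[S^2\times\mathrm{pt}]$ and $b=[\mathrm{pt}\times S^2]$. Let $S$ be the graph of $z\mapsto z^3$ and let $\Phi=\mathrm{pt}\times S^2$. Then $[S]=a+3b$ and $e=8$. The class $t=a-b$ has square $-2$, lies in $H_2(W)$, and satisfies \eqref{cond}. The reflection $\varphi=r_t$ exchanges $a$ and $b$. We have $t\cdot2b=2$ and $t\cdot2a=-2$, which is \eqref{sep} for $j=1$.

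Let $X=\CP\#n(-\CP)$ with $n\geq1$, and let $H,E_1,\dots,E_n$ be the usual basis. Regard $E_1$ as the blow-up of the node of a nodal cubic. Let $S$ and $\Phi$ be the proper transforms of the cubic and of a general line through the node. Then
\[
[S]=3H-2E_1,\qquad[A]=2H-2E_1,\qquad e=7,
\]
and $H_2(W)$ consists of the classes whose $H$-coefficient is even. Condition \eqref{cond} says that $t\equiv E_1+\dots+E_n$ modulo $2$ and $t^2>-n-4$. For $n=1$, take $t=E_1$ and $\varphi=r_{E_1}$. Then \eqref{sep} holds for $j=1$, and (1) follows.

For $n\geq2$, put
\[
u_1=E_1+E_2,\qquad u_2=4H-3E_1-3E_2,\qquad\varphi=r_{u_1}r_{u_2}.
\]
Both $u_i$ lie in $H_2(W)$ and have square $-2$, and $u_1\cdot u_2=6$. Record a class $x$ by the pair $(p,q)=(x\cdot u_1,x\cdot u_2)$. The class $[A]$ gives $(2,2)$, and the reflections act by
\[
r_{u_1}:(p,q)\mapsto(-p,\,q+6p),\qquad r_{u_2}:(p,q)\mapsto(p+6q,\,-q).
\]
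Let $Q_1=\{p<0<p+q\}$ and $Q_2=\{q<0<p+q\}$. Then $r_{u_1}$ maps $(2,2)$ and $Q_2$ into $Q_1$, while $r_{u_2}$ maps $(2,2)$ and $Q_1$ into $Q_2$. So for each $j\neq0$ there is an $i$ with $u_i\cdot\varphi^j[A]<0$. The class $t=u_i+E_3+\dots+E_n$ has square $-n$ and satisfies \eqref{cond}. It also satisfies \eqref{sep}, since $\varphi^j[A]$ lies in the span of $H,E_1,E_2$. This proves (2).
\end{proof}

\begin{rem}
The inequality in \eqref{cond} must be strict. If $S$ is the diagonal in $S^2\times S^2$ and $t=a-b$, then $t^2+e-2=0$, and both $2a$ and $2b$ are represented by spheres in the complement of $\Sigma$.
\end{rem}

\begin{proof}[Proof of \textup{(3)}]
Let $\mathbb{F}_k$ be the $k$-th Hirzebruch surface, with disjoint sections $\Sigma$ and $S$ of squares $k$ and $-k$. Write
\[
X=\mathbb{F}_k\#\CP\#(m-1)(-\CP),
\]
where the sums are formed away from the two sections. The exterior of $\Sigma$ is
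\[
W=D\#\CP\#(m-1)(-\CP),
\]
where $D$ is a disk bundle neighborhood of $S$. It is simply-connected and bounded by a lens space. The group $H_2(W)$ has an orthogonal basis $S,L,e_1,\dots,e_{m-1}$, where $L$ is a line in the $\CP$ summand and $e_i^2=-1$.

Since $k$ is not a square, Pell's equation $x^2-ky^2=1$ has a solution in positive integers. After squaring $x+y\sqrt k$, we may assume that $x\equiv1$ modulo $k$. Define an isometry of $H_2(W)$ by
\[
L\mapsto xL+yS,\qquad S\mapsto kyL+xS,\qquad e_i\mapsto e_i .
\]
It fixes the generator $S/k$ of $H_2(W)^*/H_2(W)$. By Boyer's theorem it is induced by a homeomorphism $h$ of $X$ that is the identity near $\Sigma$. Put $\varphi=h_*$. For $j\neq0$ we have $\varphi^jL=x_jL+y_jS$, where
\[
x_j^2-ky_j^2=1,\qquad x_j>0,\qquad y_j\neq0 .
\]

Suppose that a diffeomorphism of $(X,\Sigma)$ induces $\varphi^j$. Then $L$ and $x_jL+y_jS$ are both represented by spheres in $W$, and they lie in the same half-cone. The class $E_1+\dots+E_k$ in $k(-\CP)$ is represented by a sphere with neighborhood $D$. Hence $W$ embeds in
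\[
Z=k(-\CP)\#\CP\#(m-1)(-\CP),
\]
with $S$ going to $E_1+\dots+E_k$. Let $\varepsilon$ be the sign of $y_j$, and put
\[
c=3L+\varepsilon(E_1+\dots+E_k)+e_1+\dots+e_{m-1}.
\]
This class is characteristic, and $c^2-\sigma(Z)=8$. We have $c\cdot L=3$, while
\[
c\cdot(x_jL+y_jS)=3x_j-k|y_j|<0,
\]
because $k^2y_j^2-9x_j^2=k(k-9)y_j^2-9>0$. This contradicts Lemma~\ref{sign}.
\end{proof}

For the last case we recall three known results.

\begin{itemize}
\item[(a)] Let $\Sigma$ be an oriented surface in a closed simply-connected 4-manifold $X$, and suppose that $\pi_1(X\setminus\Sigma)$ is finite cyclic. Let $\gamma\subset\Sigma$ be a non-separating simple closed curve, framed so that its push-off is null-homotopic in $X\setminus\Sigma$. The \emph{rim torus} $R_\gamma$ is the product of $\gamma$ with a meridian of $\Sigma$. The $1$-twist rim surgery with a knot $K$ is a knot surgery along $R_\gamma$ with a particular gluing \cite{Kim}. It changes neither the diffeomorphism type of $X$, nor $\pi_1(X\setminus\Sigma)$, nor the homeomorphism type of the pair $(X,\Sigma)$ \cite{KR1,KR2}.
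\item[(b)] Let $V$ be the exterior of a regular fiber in the rational elliptic surface $E(1)$. Every orientation-preserving diffeomorphism of $\partial V=T^3$ extends over $V$; see \cite[Section 8.3]{GS}.
\item[(c)] Let $Z$ be closed and simply-connected with $b^+(Z)>1$. Let $R\subset Z$ be a homologically essential torus that is a regular fiber in a cusp neighborhood and has simply-connected complement. Knot surgery along $R$ with a knot $K$ multiplies the Seiberg--Witten series of $Z$ by $\Delta_K(\exp2[R])$, where $\Delta_K$ is the symmetrized Alexander polynomial \cite{FSknot}.
\end{itemize}

\begin{proof}[Proof of \textup{(4)}]
Let $C\subset\CP$ be a smooth cubic defined over $\R$, so that $\pi_1(\CP\setminus C)=\Z/3$. Choose simple closed curves $\gamma_1,\gamma_2,\gamma_3$ on $C$ such that $[\gamma_1],[\gamma_2]$ is a basis of $H_1(C)$ and $[\gamma_3]=[\gamma_1]+[\gamma_2]$. For $i=1,2,3$ in turn, perform $1$-twist rim surgery along $\gamma_i$ with the torus knot $K_i=T(2,2i+1)$. Take each rim torus closer to the surface than the previous one. Call the resulting torus $\Sigma\subset\CP$.

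By (a) there is a homeomorphism $\psi:(\CP,C)\to(\CP,\Sigma)$. Complex conjugation $\kappa$ preserves $C$ and acts by $-1$ on $H_2(\CP)$. So we may assume that $\psi_*=1$, and $h=\psi\kappa\psi^{-1}$ is a homeomorphism of $(\CP,\Sigma)$ that induces $-1$.

Blow up nine points on $\Sigma$, and let $U$ be the exterior of the proper transform. Put $Z=U\cup_{T^3}V$. Before the rim surgeries this manifold is the $K3$ surface, whose Seiberg--Witten series is $1$. At every stage the two sides of $T^3$ are simply-connected, since an exceptional sphere kills the meridian. It follows that $\gamma\mapsto[R_\gamma]$ identifies $H_1(\Sigma)$ with a rank two lattice $\Lambda\subset H_2(Z)$, and that each new rim torus has simply-connected complement. By (b), each new rim torus is also a regular fiber of a cusp neighborhood in $V$. Writing $R_i=[R_{\gamma_i}]$, we obtain from (c)
\[
SW(Z)=\prod_{i=1}^3\Delta_{K_i}(\exp2R_i).
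\]
The polynomial $\Delta_{K_i}$ has top degree $i$. So the convex hull of the basic classes is a hexagon in $\Lambda\otimes\R$ with edge vectors $\pm4R_1$, $\pm8R_2$ and $\pm12R_3$. These vectors have different divisibilities in $\Lambda$. Hence an automorphism of $\Lambda$ that preserves the hexagon sends each $R_i$ to $\pm R_i$. Since $R_3=R_1+R_2$, it equals $\pm1$, and its determinant is $1$.

Suppose that a diffeomorphism $g$ of $(\CP,\Sigma)$ induces $-1$. Since $[\Sigma]\neq0$, it reverses the orientations of $\Sigma$ and of its normal bundle. After an isotopy of pairs, $g$ is complex conjugation in standard charts around the nine points, so it lifts to the blow-up. After a further isotopy the lift is a bundle map near the proper transform. It restricts to a diffeomorphism of $U$, which extends over $Z$ by (b). The extension preserves the set of basic classes and acts on $\Lambda$ by $[R_\gamma]\mapsto-[R_{g(\gamma)}]$. This map has determinant $-1$, because $g$ reverses the orientation of $\Sigma$. This is a contradiction.
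\end{proof}

\subsection{Proof of the main results}

We use the two theorems on which the construction of \cite{KMukT} rests.
\begin{itemize}
\item (Wall \cite{Wall}.) Let $N$ be a closed simply-connected smooth 4-manifold whose intersection form is indefinite or has rank at most $8$. Then every isometry of $H_2(N\#S^2\times S^2)$ is induced by a diffeomorphism.
\item (Perron \cite{Per} and Quinn \cite{Qui}; see also the correction in \cite{GGHKP}.) An orientation-preserving homeomorphism of a closed simply-connected 4-manifold that acts trivially on $H_2$ is topologically isotopic to the identity.
\end{itemize}

\begin{proof}[Proof of Theorems~\ref{planes}, \ref{tori} and~\ref{spheres}]
Let $X$, $\Sigma$, $\varphi$ and $h$ be as in the proof of Theorem~\ref{nonsmooth}. In each case $\varphi$ is induced by an orientation-preserving diffeomorphism $f$ of $X$.
\begin{itemize}
\item In case (1), exchange the factors of $S^2\times S^2$, or use complex conjugation on the $-\CP$ summand.
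\item In case (2), $\varphi$ fixes $E_3,\dots,E_n$. Apply Wall's theorem to $\CP\#2(-\CP)\cong(-\CP)\#S^2\times S^2$. Isotope the resulting diffeomorphism so that it fixes a ball, and extend it by the identity over the other summands.
\item In case (3), apply Wall's theorem with $N=\CP\#(m-1)(-\CP)$.
\item In case (4), take complex conjugation.
\end{itemize}

The surfaces $f^j(\Sigma)$ satisfy condition (iii) of Definition~\ref{def} by construction. The homeomorphism $f^jh^{-j}$ acts trivially on homology, so it is topologically isotopic to the identity. It takes $\Sigma$ to $f^j(\Sigma)$, which gives (i). In cases (1)--(3) it agrees with $f^j$ on $\Sigma$, so the embeddings are topologically isotopic as maps.

Suppose that $f^i(\Sigma)$ and $f^j(\Sigma)$ are smoothly isotopic. Then so are $\Sigma$ and $f^{j-i}(\Sigma)$. Composing $f^{j-i}$ with the end of an ambient isotopy gives a diffeomorphism of $(X,\Sigma)$ that induces $\varphi^{j-i}$. By Theorem~\ref{nonsmooth}, this is impossible for $j-i=1$ in cases (1) and (4), and for all $j\neq i$ in cases (2) and (3). This gives (ii).

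Cases (1) and (2) prove Theorem~\ref{planes}. Case (4) proves Theorem~\ref{tori}; the torus is topologically isotopic to the cubic because $\psi_*=1$. Theorem~\ref{spheres} is case (3) with the orientation of $X$ reversed. Here we use that $\mathbb{F}_k$ has an orientation-reversing diffeomorphism that exchanges its two sections.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The case of $S^4$ is Remark~\ref{S4}. The statement about connected surfaces follows from Theorems~\ref{planes} and~\ref{tori}.

In general, after reversing the orientation if necessary, write $X=X_0\#X_1$ with $X_0=\CP$ or $S^2\times S^2$. Take $\Sigma\subset X_0$, $\varphi$, $h$ and $f$ as above. Form the connected sum in a ball $B$ disjoint from $\Sigma$. After a smooth isotopy, $f$ is the identity on $B$. By the annulus theorem \cite{Qui82}, the same holds for $h$ after a topological isotopy supported away from $\Sigma$. Extend $f$ and $h$ by the identity over $X_1$.

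In each summand of $X_1$ choose one sphere: a line in $\pm\CP$, or $S^2\times\mathrm{pt}$ in $S^2\times S^2$. Let $J$ be the union of these spheres. The surfaces $\Sigma\sqcup J$ and $f(\Sigma)\sqcup J$ are related by $f$. They are topologically isotopic, since $fh^{-1}$ acts trivially on $H_2(X)$.

Suppose that they are smoothly isotopic. Then some diffeomorphism $g$ of $X$ preserves $\Sigma\sqcup J$ and induces $\varphi\oplus1$ on $H_2(X_0)\oplus H_2(X_1)$. Since $\Sigma$ is not a sphere, $g(\Sigma)=\Sigma$. The action on homology shows that $g$ preserves each component of $J$ with its orientation. The group of orientation-preserving diffeomorphisms of $S^2$ is connected, and so is the space of maps $S^2\to SO(2)$. So after an isotopy supported away from $\Sigma$, the map $g$ is the identity near $J$.

Blow down the components of $J$ of square $\pm1$, and do surgery on those of square $0$. This returns the pair $(X_0,\Sigma)$, and $g$ descends to a diffeomorphism of this pair. Since $H_2(X\setminus J)$ injects into $H_2(X)$, the new diffeomorphism induces $\varphi$. This contradicts Theorem~\ref{nonsmooth}.
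\end{proof}

\end{document}
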